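\documentclass[11pt,a4paper]{article}
\usepackage{geometry}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{hypothesis}{Hypothesis}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{Full well-posedness of stochastic 2D Euler equations\\ with a measure as initial vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Euler equations on the two-dimensional torus with an arbitrary finite signed measure as initial vorticity. This includes point vortices and vortex sheets of any sign. We construct a transport noise, continuous in space and of arbitrarily small intensity, which makes the problem globally well posed for \emph{every} such measure. There is a pathwise unique solution among those whose vorticity has bounded mass and is square integrable away from the initial time. It depends continuously on the datum in the weak-$*$ topology, and it is the vanishing viscosity limit. The noise does not depend on the datum. It is a sum of shear flows with a generic lacunary sequence of frequencies.

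\bigskip
\noindent\textbf{MSC (2020):} 60H50 (Regularization by noise); 35Q31 (Euler equations); 76B47 (Vortex flows)
\end{abstract}

\section{Introduction}

The 2D Euler equations in vorticity form,
\begin{equation}\label{euler}
\partial_t\xi+u\cdot\nabla\xi=0,\qquad u=K*\xi,\qquad \xi|_{t=0}=\mu,
\end{equation}
where $K$ is the Biot--Savart kernel, are well posed for bounded vorticity \cite{Yud}. They are not well posed for the idealized structures of vortex dynamics, where $\mu$ is a measure. Solutions exist for finite energy measures of one sign \cite{Delort,Schochet} (see \cite{Li} for recent work on the general case). But point vortices may collapse \cite{MP}, and one vortex may burst into three \cite{GP}. In the plane, uniqueness fails already for vorticity in $L^p$, $p<\infty$: see \cite{Vishik} for the forced equation and the recent preprints \cite{Choi,Coic,HQSZ} for the unforced one.

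Flandoli, Gubinelli and Priola \cite{FGP} asked whether the situation improves for the equation with transport noise,
\begin{equation}\label{seuler}
d\xi+u\cdot\nabla\xi\,dt+\sum_k\sigma_k\cdot\nabla\xi\circ d\beta^k_t=0,\qquad \xi|_{t=0}=\mu .
\end{equation}
They proved that a generic smooth noise prevents collapse in the associated system of finitely many point vortices. They left open the regularization of (\ref{seuler}) itself, and pointed out that for signed Dirac masses even the meaning of the Eulerian equation is unclear.

Much has been learned since. With smooth noise, (\ref{seuler}) is well posed for bounded vorticity \cite{BFM} and has solutions in Delort's class \cite{BM}. Galeati and Luo \cite{GL} restored uniqueness in law for a logarithmically regularized model by a very rough noise. For the Euler equations, the decisive step is due to Coghi and Maurelli \cite{CM}. With Kraichnan noise of regularity $\alpha\in(0,1)$ they obtained existence for finite energy data, and pathwise uniqueness in $L^p$ for $p>3/2$ and suitable $\alpha$. After \cite{JL} and the work of Bagnara and Galeati \cite{BG}, uniqueness is known for finite energy data with
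\begin{equation}\label{range}
\mu\in L^p,\qquad p>1,\qquad \alpha\le 1-1/p ;
\end{equation}
see \cite{GLP,LT} for further developments. Condition (\ref{range}) is dictated by scaling, and it is expected to be necessary \cite{BG,GLP}. It excludes measures for every $\alpha>0$. We know of no uniqueness theorem for (\ref{seuler}) that covers general measures, or even general $L^1$ data.

The purpose of this paper is to prove one. We show that there are smooth divergence free fields $\sigma_k$, with $\sum_k\|\sigma_k\|_\infty$ as small as we wish, such that (\ref{seuler}) has exactly one solution for \emph{every} finite signed measure $\mu$. No condition is imposed on the sign, the size, the atoms or the energy of $\mu$. The solution is a square integrable function at every positive time, so the nonlinear term has its classical meaning. All approximations of $\mu$ in the weak-$*$ sense, with or without a vanishing viscosity, lead to this same solution. The precise statement is Theorem \ref{main}.

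The result has three limitations. The noise has infinitely many modes and is continuous but not H\"older continuous, as (\ref{range}) suggests it must be; we prove nothing about uniqueness under the smooth noises of \cite{FGP}. Its frequencies must have gaps whose size comes from a compactness argument and is not explicit. Finally, uniqueness holds among solutions that are square integrable for positive times. Some restriction of this kind is necessary (Remark \ref{dirac}).

Our starting point is the scaling limit of Galeati \cite{Gal} and of Flandoli, Galeati and Luo \cite{FGL}, in which noise sent to high frequencies turns into viscosity. It was observed in \cite{FGL} that this gives an approximate form of uniqueness. We obtain exact uniqueness by placing infinitely many such limits inside one fixed noise. The use of a cascade of eddy viscosities is inspired by \cite{AV}. The passage from approximate to exact uniqueness resembles Baire category arguments, such as the one used in \cite{Gal26} for generic initial data. Two further ingredients are needed.
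\begin{itemize}
\item A smoothing estimate which is uniform over all data of bounded mass and all choices of frequencies. It builds on the dissipation of negative Sobolev norms found in \cite{CM,GGM}, and it is closed by a logarithmically supercritical argument in the spirit of \cite{Tao}.
\item Uniqueness for the Navier--Stokes equations with smooth transport noise and measure data. In the plane and without noise, this is the theorem of Gallagher and Gallay \cite{GG}. We give a blow-up proof which accommodates the noise and rests on the work of Gallay and Wayne \cite{GW}.
\end{itemize}

\noindent\textbf{Plan of the paper.} Section \ref{sec:two} introduces the noise and the notion of solution. In Section \ref{sec:main} we state and prove the main theorem. The uniqueness result for the viscous equation is proved separately in Section \ref{sec:viscous}. The known results on which we rely are stated in the appendix.

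\section{Stochastic 2D Euler equations and measure vorticity}\label{sec:two}

\subsection{The nonlinear term}

We work on $\T=\R^2/(2\pi\mathbb Z^2)$, with $u=K*\xi=\nabla^\perp\Delta^{-1}(\xi-\bar\xi)$, where $\bar\xi$ is the mean of $\xi$ and $x^\perp=(-x_2,x_1)$. The kernel $K$ is odd and smooth away from $0$. Near $0$ it differs by a smooth function from the planar kernel $K_0(x)=x^\perp/(2\pi|x|^2)$.

We write $\|\cdot\|_p$ for the $L^p$ norm and $\|\mu\|$ for the total variation, and we set
\[
\hat f(k)=\int_\T e^{-ik\cdot x}f(x)\,dx,\qquad \|f\|_{H^s}^2=\sum_{k\in\mathbb Z^2}(1+|k|^2)^s|\hat f(k)|^2 .
\]
Let $\cM_M$ be the set of signed measures with $\|\mu\|\le M$. Its elements satisfy $|\hat\mu(k)|\le M$. On $\cM_M$ the weak-$*$ topology is compact and is induced by the $H^{-2}$ norm.

Let $\cX_M$ be the set of continuous paths $\xi:[0,\infty)\to\cM_M$ such that
\begin{equation}\label{class}
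\int_s^T\|\xi_t\|_2^2\,dt<\infty\qquad\text{for all }0<s<T<\infty .
\end{equation}
Nothing is assumed about the behaviour of this integral as $s\to0$. We equip $\cX_M$ with the convergence in all the spaces $C([0,T];H^{-2})$ and $L^2(s,T;L^2)$, which makes it a Polish space.

For $\xi\in L^2$ and smooth $\phi$, the symmetrization of \cite{Delort,Schochet} gives
\begin{equation}\label{sym}
|\langle\xi,u\cdot\nabla\phi\rangle|=\frac12\Big|\iint K(x-y)\cdot(\nabla\phi(x)-\nabla\phi(y))\,\xi(x)\xi(y)\,dx\,dy\Big|\le C\|\phi\|_{C^2}\|\xi\|_1^2 .
\end{equation}
It follows that $\int_0^t\langle\xi_r,u_r\cdot\nabla\phi\rangle\,dr$ is well defined and continuous on $\cX_M$. Indeed, one uses (\ref{sym}) on a short interval $[0,s]$ and $L^2$ convergence on $[s,t]$.

\subsection{The noise}

A sequence of integers $(N_j)_{j\ge1}$ is called \emph{admissible} if
\[
N_1\ge100,\qquad N_{j+1}\ge N_j^2\quad\text{for all }j .
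\]
The same word is used for finite sequences. We fix the numbers
\[
\kappa_j=\frac19\Big(\frac9{10}\Big)^j,\qquad \nu_J=\sum_{j>J}\kappa_j=\Big(\frac9{10}\Big)^J ,
\]
so that $\nu_0=1$. With $e_1,e_2$ the canonical basis, define the shear flows
\begin{align*}
\sigma_{j,1}&=\sqrt{2\kappa_j}\cos(N_jx_1)\,e_2,& \sigma_{j,2}&=\sqrt{2\kappa_j}\sin(N_jx_1)\,e_2,\\
\sigma_{j,3}&=\sqrt{2\kappa_j}\cos(N_jx_2)\,e_1,& \sigma_{j,4}&=\sqrt{2\kappa_j}\sin(N_jx_2)\,e_1 .
\end{align*}
Let $\beta^{j,l}$ be independent Brownian motions on a stochastic basis satisfying the usual conditions. Since $\sum\|\sigma_{j,l}\|_\infty<\infty$, the divergence free field $\sum\sigma_{j,l}(x)\beta_t^{j,l}$ is almost surely continuous in $(t,x)$. Direct computation gives
\begin{equation}\label{corr}
\frac12\sum_{l=1}^4(\sigma_{j,l}\cdot\nabla)^2=\kappa_j\Delta,\qquad \sum_{l=1}^4|\sigma_{j,l}\cdot\nabla f|^2=2\kappa_j|\nabla f|^2,
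\end{equation}
\begin{equation}\label{qv}
\sum_{l=1}^4\big|\widehat{\sigma_{j,l}\cdot\nabla f}(k)\big|^2=\kappa_j\sum_\pm\Big(k_2^2|\hat f(k\pm N_je_1)|^2+k_1^2|\hat f(k\pm N_je_2)|^2\Big).
\end{equation}

\subsection{The stochastic equation}

For an intensity $\varepsilon>0$ and a viscosity $\eta\ge0$ we consider
\begin{equation}\label{E}
d\xi+u\cdot\nabla\xi\,dt+\varepsilon\sum_{j,l}\sigma_{j,l}\cdot\nabla\xi\circ d\beta^{j,l}_t=\eta\Delta\xi\,dt,\qquad\xi_0=\mu .
\end{equation}
The case of interest is $\eta=0$. As usual for rough noise, the equation is read in It\^o form, with the corrector given by (\ref{corr}). Proposition \ref{trunc} shows that this agrees with the limit of the Stratonovich equations with finitely many modes.

\begin{definition}\label{def}
A solution of (\ref{E}) is an adapted process $\xi$, with paths almost surely in $\cX_M$ for some constant $M$, such that for all smooth $\phi$ and all $t\ge0$, almost surely,
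\begin{equation}\label{weak}
\langle\xi_t,\phi\rangle=\langle\mu,\phi\rangle+\int_0^t\langle\xi_r,u_r\cdot\nabla\phi+(\varepsilon^2+\eta)\Delta\phi\rangle\,dr+\varepsilon\sum_{j,l}\int_0^t\langle\xi_r,\sigma_{j,l}\cdot\nabla\phi\rangle\,d\beta_r^{j,l}.
\end{equation}
\end{definition}

Here is the idea of the paper, in informal terms. On lengths between $1/N_{J+1}$ and $1/N_J$, the modes with $j>J$ act as a viscosity $\nu_J$. Since $\nu_J\to0$, the Reynolds number of a point vortex diverges at small scales, and the nonlinear term cannot be treated as a perturbation. However, the viscous equation is well posed for measures at \emph{every} Reynolds number. So, once $N_1,\dots,N_J$ are fixed, we can take $N_{J+1}$ so large that all solutions of (\ref{E}) stay close to the one solution of the viscous equation driven by the first $J$ levels of the noise. If this happens for infinitely many $J$, with errors tending to zero, all solutions coincide.

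\section{Main results and proofs}\label{sec:main}

\subsection{Well-posedness for every measure}

Let $G$ be a function which assigns a positive integer to each finite admissible sequence.

\begin{hypothesis}\label{hyp}
The sequence $(N_j)$ is admissible, and $N_{J+1}\ge G(N_1,\dots,N_J)$ for infinitely many $J$.
\end{hypothesis}

\begin{theorem}\label{main}
There is a function $G$ such that, under Hypothesis \ref{hyp}, the following holds for every $\varepsilon>0$ and on every stochastic basis.
\begin{enumerate}
\item For every finite signed measure $\mu$ on $\T$ and every $\eta\ge0$, in particular for $\eta=0$, equation (\ref{E}) has exactly one solution, up to indistinguishability. It is adapted to the completed filtration of the Brownian motions. Almost surely, $\xi_t\in L^2$ and $\|\xi_t\|_1\le\|\mu\|$ for all $t>0$.
\item If $\mu_n\to\mu$ in the weak-$*$ sense and $\eta_n\to\eta$ in $[0,\infty)$, the corresponding solutions converge in probability in $C([0,T];H^{-2})$ and in $L^2(s,T;L^2)$, for all $0<s<T$.
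\end{enumerate}
\end{theorem}

\begin{remark}
Hypothesis \ref{hyp} is generic, whatever $G$ is. The admissible sequences form a closed subset of the Polish space $\mathbb N^{\mathbb N}$. For each $n$, those which satisfy $N_{J+1}\ge G(N_1,\dots,N_J)$ for some $J\ge n$ form an open dense subset of it. So the hypothesis holds on a residual set.
\end{remark}

Replacing $\xi_t$ by $\varepsilon^{-2}\xi_{t/\varepsilon^2}$ and $\beta_t$ by $\varepsilon\beta_{t/\varepsilon^2}$ changes $(\varepsilon,\eta,\mu)$ into $(1,\eta/\varepsilon^2,\mu/\varepsilon^2)$. \emph{We therefore take $\varepsilon=1$ from now on.} Until Section \ref{sec:proof}, $(N_j)$ is an arbitrary admissible sequence. The constants in Sections \ref{sec:diss} and \ref{sec:conc} depend neither on this sequence nor on $\eta$.

\subsection{Dissipation produced by the noise}\label{sec:diss}

For $R\ge1$ and $k\ne0$ set
\[
m_R(k)=\min\{|k|^{-1},R|k|^{-2}\},\qquad \lambda(k)=(\log3|k|)^{-1/2},
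\]
and let $m_R(0)=0$. We shall follow the quantities
\[
y_R=\sum_{k\neq0}m_R(k)|\hat\xi(k)|^2,\qquad Z_R=\sum_{k\ne0}\lambda(k)|k|^2m_R(k)|\hat\xi(k)|^2,\qquad \cD=Z_1=\sum_{k\ne0}\lambda(k)|\hat\xi(k)|^2 .
\]
Thus $y_1$ is a multiple of the kinetic energy, and $y_R$ approximates the squared $H^{-1/2}$ norm as $R\to\infty$. For a weight $m$ put $D[m]=\sum_j\kappa_jD_j[m]$, where
\[
D_j[m](k)=\sum_\pm\Big(k_2^2\big(m(k)-m(k\pm N_je_1)\big)+k_1^2\big(m(k)-m(k\pm N_je_2)\big)\Big).
\]

\begin{lemma}\label{noise}
For all $R\ge1$ and $k\neq0$ we have $D[m_R](k)\ge\frac23\lambda(k)|k|^2m_R(k)$.
\end{lemma}

\begin{proof}
If $m_R\le m$ everywhere, with equality at $k$, then $D[m_R](k)\ge D[m](k)$. So it is enough to treat $m(k)=|k|^{-s}$, $m(0)=0$, for $s=1,2$. Let $r=|k|$, and let $J\ge0$ be the number of indices $j$ with $N_j<3r$.

If $j>J$, all the shifted frequencies have length at least $2r$. Their weight is at most $m(k)/2$, and $D_j[m](k)\ge r^2m(k)$.

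Let $j=J$. For $h=k\pm N_je_1$ we have $|k_2|\le\min\{r,|h|\}$, so $k_2^2m(h)\le r^{2-s}$. The same holds in the other direction. Hence $D_J[m](k)\ge-2r^2m(k)$.

If $j<J$, then $N_j\le100^{j-J}N_J<3r\cdot100^{j-J}$. On the ball of radius $0.03\,r$ about $k$, the Hessian of $|x|^{-s}$ has norm at most $7r^{-s-2}$. Therefore
\[
D_j[m](k)\ge-7N_j^2m(k)\ge-63\cdot10^{4(j-J)}r^2m(k).
\]
Moreover $63\sum_{j<J}10^{4(j-J)}\kappa_j\le\kappa_J$.

For $J\ge1$ we conclude that $D[m](k)\ge(\nu_J-3\kappa_J)r^2m(k)=\frac23\nu_Jr^2m(k)$. The last bound also holds for $J=0$. Finally $2^J\le\log3r$, because $10^{2^J}\le N_J<3r$ when $J\ge1$. Thus $\nu_J\ge2^{-J/2}\ge\lambda(k)$.
\end{proof}

The nonlinear term contributes to the evolution of $y_R$ through
\[
\cN_R=-2\sum_km_R(k)\,\overline{\hat\xi(k)}\;\widehat{u\cdot\nabla\xi}(k).
\]

\begin{lemma}\label{nonlin}
Let $\xi\in L^2$. Then $\cN_1=0$ and, with an absolute constant $C$,
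\[
|\cN_R|\le\tfrac13Z_R+C\,\cD\,y_R\log(e+y_R)\qquad\text{for all }R\ge1 .
\]
\end{lemma}

\begin{proof}
Write $m=m_R$ and $y=y_R$. Up to a constant factor, $\cN_R$ equals
\[
\sum_{p+q+k=0}(p^\perp\cdot q)\,|p|^{-2}m(k)\,\hat\xi(p)\hat\xi(q)\hat\xi(k),
\]
where the three frequencies are nonzero. The coefficient is at most $R|p|^{-1}|k|^{-1}$ in modulus, and $|k|^{-1}\hat\xi(k)\in\ell^{4/3}$. So the series converges absolutely, by Young's inequality. On the set $p+q+k=0$ the factor $p^\perp\cdot q$ is totally antisymmetric in $(p,q,k)$. After symmetrization the coefficient becomes $\frac16(p^\perp\cdot q)\,\delta$, up to a sign, with
\[
\delta=\big(|p|^{-2}-|k|^{-2}\big)\big(m(q)-m(k)\big)-\big(|q|^{-2}-|k|^{-2}\big)\big(m(p)-m(k)\big).
\]
By symmetry it is enough to estimate the terms with $|p|\le|q|\le|k|$. If $|p|\ge R$, then $m=R|\cdot|^{-2}$ at all three frequencies, and $\delta=0$. In particular $\cN_1=0$.

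In general $|k|-|q|\le|p|$. Also $m(k)$ decreases with $|k|$, while $|k|^2m(k)$ does not decrease. Hence
\[
|p||q||\delta|\le|p||q|\Big(\frac1{|p|^2}\,\frac{2|p|}{|q|}\,m(q)+\frac{2|p|}{|q|^3}\,m(p)\Big)\le4m(q)\le8\sqrt{m(q)m(k)} .
\]
Using $2ab\le a^2+b^2$ on the factors with frequencies $q$ and $k$, we get
\[
|\cN_R|\le\sum_{k\ne0}m(k)|\hat\xi(k)|^2A(k),\qquad A(k)=C\sum_{0<|p|\le|k|,\ |p|<R}|\hat\xi(p)| .
\]
The Cauchy--Schwarz inequality gives two bounds:
\[
A(k)\le Cy^{1/2}|k|^{3/2},\qquad A(k)\le C\cD^{1/2}\lambda(k)^{-1/2}|k| .
\]
Since $\lambda(k)\ge c|k|^{-1/4}$, the first one yields $A(k)\le\frac13\lambda(k)|k|^2$ for $|k|\ge C_1(e+y)^2$, if $C_1$ is large enough. For the other values of $k$, the second one yields
\[
A(k)\le\tfrac13\lambda(k)|k|^2+C\cD\lambda(k)^{-2}\le\tfrac13\lambda(k)|k|^2+C\cD\log(e+y).
\]
Summing over $k$ proves the lemma.
\end{proof}

\begin{lemma}\label{ito}
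Let $\xi$ be a solution, $R\ge1$ and $s>0$. On $[s,\infty)$ the process $y_R$ is a continuous semimartingale, and for some continuous local martingale $L$,
\begin{equation}\label{dy}
dy_R+\tfrac23Z_R\,dt\le\cN_R\,dt+dL .
\end{equation}
\end{lemma}

\begin{proof}
By (\ref{class}) and Fubini's theorem we may decrease $s$ so that $\xi_s\in L^2$ almost surely. We apply Theorem \ref{A:ito} to $\xi-\bar\xi$ in the triple $L^2\subset H^{-1}\subset H^{-2}$ of mean zero spaces, where $H^{-1}$ carries the equivalent norm $y_R^{1/2}$. By (\ref{class}), the Laplacian and the noise coefficients have the required integrability. So does the nonlinear term, since $u\cdot\nabla\xi=\nabla^\perp\cdot\dv(u\otimes u)$ and
\[
\|u\cdot\nabla\xi\|_{H^{-2}}\le C\|u\|_4^2\le C\|\xi\|_{4/3}^2\le C\|\xi\|_1\|\xi\|_2 .
\]
Using (\ref{qv}), $\sum\kappa_j=1$ and a shift of the summation index, we find
\[
dy_R=-\sum_{k\neq0}\big(D[m_R](k)+2\eta|k|^2m_R(k)\big)|\hat\xi(k)|^2\,dt+\cN_R\,dt+dL .
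\]
Lemma \ref{noise} gives (\ref{dy}).
\end{proof}

\subsection{Estimates against concentration}\label{sec:conc}

The next result turns the qualitative condition (\ref{class}) into a bound which involves only the mass.

\begin{proposition}\label{smooth}
For all $M>0$, $0<s<T$ and $\delta>0$ there is $\Lambda=\Lambda(M,s,T,\delta)$ such that every solution with paths in $\cX_M$ satisfies
\[
P\Big(\int_s^T\|\xi_t\|_{H^{1/4}}^2\,dt>\Lambda\Big)\le\delta .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: the energy.} Since $|\hat\xi(k)|\le M$ and $\sum|k|^{-4}\lambda(k)^{-1}<\infty$,
\[
y_1\le M\sum_{k\ne0}|k|^{-2}|\hat\xi(k)|\le CM\cD^{1/2}.
\]
Fix $\tau>0$. For $t\geq\tau$ we then have $2(t-\tau)y_1\le\frac13(t-\tau)^2\cD+CM^2$. As $\cN_1=0$, (\ref{dy}) gives
\[
(t-\tau)^2y_1(t)+\frac13\int_\tau^t(r-\tau)^2\cD\,dr\le CM^2(t-\tau)+\int_\tau^t(r-\tau)^2\,dL .
\]
We localize, take expectations, and let $\tau\to0$. By Fatou's lemma,
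\begin{equation}\label{energy}
E\int_0^Tt^2\,\cD\,dt\le CM^2T .
\end{equation}

\emph{Step 2: half a derivative more.} The function $\Phi(y)=\log\log(e+y)$ is nonnegative, increasing and concave on $[0,\infty)$, and $\Phi'(y)\,y\log(e+y)\le1$. By It\^o's formula and Lemmas \ref{nonlin} and \ref{ito},
\[
d\Phi(y_R)+\tfrac13\Phi'(y_R)Z_R\,dt\le C\cD\,dt+\Phi'(y_R)\,dL .
\]
Take $\tau=s/2$ and multiply by $t-\tau$. Since $\Phi(y_R)\le y_R\le C\cD$, we obtain on $[\tau,T]$
\[
X_t:=(t-\tau)\Phi(y_R(t))+\frac13\int_\tau^t(r-\tau)\Phi'(y_R)Z_R\,dr\le C(1+T)\int_\tau^t\cD\,dr+L'_t ,
\]
where $L'$ is a local martingale with $L'_\tau=0$. Stop the nonnegative process $X$ when it reaches a level $A$, and use (\ref{energy}). This gives
\[
P\Big(\sup_{[\tau,T]}X\ge A\Big)\le\frac{C(M,s,T)}A .
\]
Choose $A$ so that the right side is at most $\delta$. Outside this event, $y_R\le\exp\exp(A/\tau)$ on $[s,T]$. So $\Phi'(y_R)$ is bounded below there, and $\int_s^TZ_R\,dt\le\Lambda'$ with $\Lambda'$ independent of $R$.

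The events $\{\int_s^TZ_R\,dt>\Lambda'\}$ increase with $R$, so their union has probability at most $\delta$. Finally, $Z_R$ increases to $\sum_{k\neq0}\lambda(k)|k||\hat\xi(k)|^2$. Together with $|\hat\xi(0)|\le M$, this sum controls $\|\xi\|^2_{H^{1/4}}$.
\end{proof}

\begin{corollary}\label{tight}
Consider all solutions with paths in $\cX_M$, for all admissible sequences and all $\eta\in[0,M]$. Their laws form a tight family on $\cX_M$.
\end{corollary}

\begin{proof}
By (\ref{sym}) and (\ref{weak}), for each smooth $\phi$,
\begin{equation}\label{incr}
E|\langle\xi_t-\xi_r,\phi\rangle|^4\le C(M,\phi)|t-r|^2\qquad\text{when }|t-r|\le1 .
\end{equation}
So each Fourier coefficient is tight as a continuous process. The coefficients are bounded by $M$, and hence the laws are tight on $C([0,\infty);\cM_M)$. Now use Proposition \ref{smooth} on the intervals $[1/n,n]$, with summable values of $\delta$, and the inequality
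\begin{equation}\label{interp}
\|f\|_2\le C\|f\|_{H^{-2}}^{1/9}\|f\|_{H^{1/4}}^{8/9}.
\end{equation}
By this inequality, a sequence which converges in $C([s,T];H^{-2})$ and is bounded in $L^2(s,T;H^{1/4})$ converges in $L^2(s,T;L^2)$.
\end{proof}

\subsection{One gap gives approximate uniqueness}

The following proposition defines the function $G$ of Theorem \ref{main}. Its proof uses Theorem \ref{viscous} below.

\begin{proposition}\label{gap}
For every admissible $(N_1,\dots,N_J)$ there is an integer $G=G(N_1,\dots,N_J)$ with the following property. Take any admissible continuation of the sequence with $N_{J+1}\ge G$. Let $\xi,\xi'$ be solutions with paths in $\cX_J$, on the same stochastic basis and with the same Brownian motions. Suppose that their data $\mu,\mu'$ and viscosities $\eta,\eta'\in[0,J]$ satisfy
\[
\|\mu-\mu'\|_{H^{-2}}+|\eta-\eta'|\le1/G .
\]
Then
\[
E\sup_{t\le J}\|\xi_t-\xi'_t\|_{H^{-2}}\le1/J .
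\]
\end{proposition}

\begin{proof}
Suppose that the property fails for $G=n$, for every $n$. We get admissible sequences $(N_j^n)$ which begin with $N_1,\dots,N_J$ and have $N^n_{J+1}\ge n$, and pairs of solutions $\xi^n,\xi'^n$ such that
\begin{equation}\label{far}
E\sup_{t\le J}\|\xi^n_t-\xi'^n_t\|_{H^{-2}}>1/J .
\end{equation}
Along a subsequence, both data converge to the same $\mu\in\cM_J$ and both viscosities to the same $\eta\in[0,J]$. Let $\beta^n$ be the vector of the $4J$ Brownian motions with $j\le J$. By Corollary \ref{tight} we may assume that $(\xi^n,\xi'^n,\beta^n)$ converges in law, in $\cX_J\times\cX_J\times C([0,\infty);\R^{4J})$, to some $(\xi,\xi',\beta)$. The increments of $\beta^n$ after time $t$ are independent of the triple up to time $t$, and this passes to the limit. Thus $\beta$ is a Brownian motion for the augmented filtration of $(\xi,\xi',\beta)$.

We pass to the limit in (\ref{weak}) with $\phi=e^{-ik\cdot x}$. The terms other than the stochastic integrals are continuous functionals on $\cX_J$. By (\ref{incr}), the stochastic integrals with $j\le J$ are approximated in mean square by their Riemann sums, uniformly in $n$. So they converge as well, jointly with the other terms.

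Let $I^n_t$ be the sum of the stochastic integrals with $j>J$. By (\ref{qv}), for $n>|k|$,
\[
E|I_t^n|^2\le2|k|^2\,E\int_0^t\sup_{|h|\ge n-|k|}|\hat\xi^n_r(h)|^2\,dr .
\]
The time integral is at most $J^2t$. For every $s\in(0,t)$ it is also at most
\[
J^2s+(n-|k|)^{-1/2}\int_s^t\|\xi_r^n\|_{H^{1/4}}^2\,dr .
\]
By Proposition \ref{smooth} it tends to zero in probability, and hence $E|I^n_t|^2\to0$. The same applies to $\xi'^n$.

Therefore $\xi$ and $\xi'$ satisfy (\ref{weak}) with the sum restricted to $j\le J$, but with the full coefficient $1+\eta$ in front of the Laplacian. This holds for trigonometric polynomials $\phi$, and then for all smooth $\phi$. The corrector of the remaining noise is only $(1-\nu_J)\Delta$. So both processes solve
\[
d\xi+u\cdot\nabla\xi\,dt+\sum_{j\le J}\sum_l\sigma_{j,l}\cdot\nabla\xi\circ d\beta_t^{j,l}=(\nu_J+\eta)\Delta\xi\,dt,\qquad\xi_0=\mu .
\]
Since $\nu_J>0$, Theorem \ref{viscous} gives $\xi=\xi'$ almost surely. The functional in (\ref{far}) is bounded and continuous on $\cX_J\times\cX_J$, so we have a contradiction.
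\end{proof}

\subsection{Infinitely many gaps give well-posedness}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $G$ from Proposition \ref{gap} and assume Hypothesis \ref{hyp}. The conclusion of that proposition then holds for our fixed noise and arbitrarily large $J$.

\emph{Uniqueness.} Let $\xi,\xi'$ be solutions with the same $\mu$ and $\eta$, and let $T>0$. For all large $J$ their paths lie in $\cX_J$, and $\eta,T\le J$. Hence $E\sup_{t\le T}\|\xi_t-\xi_t'\|_{H^{-2}}\le1/J$ for infinitely many $J$, and $\xi=\xi'$.

\emph{Convergence.} Let $\xi^n$ be solutions with paths in one space $\cX_M$, with data $\mu_n\to\mu$ and viscosities $\eta_n\to\eta$. Fix $T$ and a large $J$ as above. For all large $n,n'$, Proposition \ref{gap} gives
\[
E\sup_{t\le T}\|\xi^n_t-\xi^{n'}_t\|_{H^{-2}}\le1/J .
\]
So $(\xi^n)$ is Cauchy in probability in $C([0,T];H^{-2})$. By Proposition \ref{smooth} and (\ref{interp}), it is also Cauchy in probability in $L^2(s,T;L^2)$. It therefore converges in probability in $\cX_M$ to an adapted process $\xi$. All the terms of (\ref{weak}) converge, the stochastic ones by the It\^o isometry and dominated convergence. Thus $\xi$ is a solution with datum $\mu$ and viscosity $\eta$.

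\emph{Existence.} Let $\mu_n$ be mollifications of $\mu$, and let $\eta_n=\eta+1/n$. Theorem \ref{A:visc} provides solutions $\xi^n$ with paths in $\cX_{\|\mu\|}$, adapted to the Brownian filtration. Their limit $\xi$ is a solution with the same two properties. Since $\|\xi^n_t\|_2$ is nonincreasing, along an almost surely convergent subsequence we have, for all $t>0$,
\[
\|\xi_t\|_2^2\le\liminf_n\|\xi_t^n\|_2^2\le\frac2t\int_{t/2}^t\|\xi_r\|_2^2\,dr<\infty .
\]
This proves the first assertion. A weak-$*$ convergent sequence of measures is bounded, so the second assertion follows from the convergence step and uniqueness.
\end{proof}

\subsection{Consequences and comments}

For (\ref{euler}), the limit of shrinking vortex blobs is known up to the first collapse \cite{MP}. With our noise the limit exists for all times, as a special case of Theorem \ref{main}.

\begin{corollary}
Assume Hypothesis \ref{hyp}, and let $\eta=0$ and $\mu=\sum_{i=1}^n\omega_i\delta_{x^i}$. The solutions issued from any smooth weak-$*$ approximations of $\mu$ converge in probability in $C([0,T];H^{-2})$, for every $T$, to the solution issued from $\mu$. This solution is continuous in probability with respect to $(\omega_i,x^i)_{i\le n}\in(\R\times\T)^n$, including at configurations where some of the points coincide.
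\end{corollary}

Next we check that our equation is the limit of equations of the type considered in \cite{FGP}.

\begin{proposition}\label{trunc}
Assume Hypothesis \ref{hyp}, and let $\eta=0$ and $\mu\in L^\infty$. Let $\xi^n$ be the bounded solution of the Stratonovich equation (\ref{E}) with the sum restricted to $j\le n$. Then $\xi^n$ converges to the solution $\xi$ of Theorem \ref{main}, in probability in $C([0,T];H^{-2})$.
\end{proposition}

\begin{proof}
By \cite{BFM}, $\xi^n$ exists and $\|\xi_t^n\|_\infty\le\|\mu\|_\infty$. It satisfies (\ref{incr}), so the laws are tight on $C([0,\infty);H^{-2})$. On bounded subsets of $L^\infty$, convergence in $H^{-2}$ implies uniform convergence of the velocities. The corrector $(1-\nu_n)\Delta$ tends to $\Delta$, and the stochastic integrals with $j>J$ have variance $O(\nu_J)$, uniformly in $n$. As in Proposition \ref{gap}, every limit in law of $(\xi^n,\xi,\beta)$ therefore consists of two solutions of (\ref{E}) with the same noise. They coincide by Theorem \ref{main}, so $\xi^n-\xi\to0$ in probability.
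\end{proof}

\begin{remark}\label{dirac}
Condition (\ref{class}) cannot simply be dropped. The equation $dX=\sum\sigma_{j,l}(X)\,d\beta^{j,l}$, $X_0=x$, has bounded continuous coefficients, so it has a probabilistically weak solution. By It\^o's formula, $\delta_{X_t}$ satisfies (\ref{weak}) with $\eta=0$, under the usual convention that a point vortex does not act on itself. Theorem \ref{main} shows that this process is a limit neither of vortex blobs nor of viscous solutions. In those limits the vortex spreads at once, as passive particles do in rough Brownian flows \cite{LJR}.
\end{remark}

\section{Viscous flows are determined by their initial measure}\label{sec:viscous}

This section is independent of Section \ref{sec:main}. Solutions are understood as in Definition \ref{def}, in weak It\^o form and with paths in some $\cX_M$.

\begin{theorem}\label{viscous}
Let $\gamma>0$, let $\sigma_1,\dots,\sigma_m$ be smooth divergence free fields on $\T$, and let $\mu$ be a finite signed measure. Any two solutions of
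\begin{equation}\label{NS}
d\xi+u\cdot\nabla\xi\,dt+\sum_{k=1}^m\sigma_k\cdot\nabla\xi\circ d\beta^k_t=\gamma\Delta\xi\,dt,\qquad\xi_0=\mu,
\end{equation}
on the same stochastic basis and with the same Brownian motions, coincide almost surely.
\end{theorem}

If two solutions separate at $t=0$, we rescale their difference around points where it is large. In the limit the noise disappears, and both solutions become the same Oseen vortex. The normalized difference becomes a nonzero solution of the equation linearized at that vortex. We begin by showing that there is no such solution.

\subsection{A Liouville lemma}

On $\R^2$ let
\[
g_t(x)=\frac1{4\pi t}e^{-|x|^2/4t},\qquad U_t(x)=K_0*g_t(x)=K_0(x)\big(1-e^{-|x|^2/4t}\big).
\]
Note that $U\cdot\nabla$ annihilates radial functions. The weight and the cancellation in Step 3 below come from \cite{GW}.

\begin{lemma}\label{liouville}
Let $\Gamma\in\R$, and let $W$ be continuous on $(0,1]\times\R^2$ with $\|W_t\|_1+t\|W_t\|_\infty\le1$. Suppose that, in the sense of distributions, $W_t\to0$ as $t\to0$ and
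\[
\partial_tW+\Gamma\,(U\cdot\nabla W+V\cdot\nabla g)=\Delta W,\qquad V=K_0*W .
\]
Then $W=0$.
\end{lemma}

\begin{proof}
We have $|U|+|V|\le Ct^{-1/2}$ and $|x||U|\le C$. By interior parabolic regularity, $\partial_tW$ and $D^2W$ are locally in $L^p$ for every $p<\infty$. This justifies the chain rules below.

\emph{Step 1: a moment bound.} The flux $F=\Gamma(UW+gV)$ satisfies $\|F_t\|_1\le Ct^{-1/2}$ and $\||x|F_t\|_1\le C$. In Duhamel's formula let the initial time tend to zero. We get $W_t=-\int_0^t\dv(g_{t-s}*F_s)\,ds$. Consequently
\begin{equation}\label{moment}
\int W_t\,dx=0,\qquad\int|x||W_t|\,dx\le C\int_0^t\big(s^{-1/2}+(t-s)^{-1/2}\big)ds\le C\sqrt t .
\end{equation}

\emph{Step 2: Gaussian decay.} Let $h=t^{-1}e^{-|x|^2/5t}$. Then $|V\cdot\nabla g|\le Ch/t$, and
\[
(\partial_t+\Gamma U\cdot\nabla-\Delta)h=\frac1{25t}\Big(\frac{|x|^2}t-5\Big)h\ge\frac h{5t}\qquad\text{for }|x|^2\ge10t .
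\]
If $A$ is large, then $Ah>1/t\geq|W|$ for $|x|^2\le10t$. So $z=(W-Ah)_+$ is supported in $\{|x|^2\ge10t\}$. For $A$ large, Kato's inequality also gives
\[
\partial_tz+\Gamma U\cdot\nabla z\le\Delta z .
\]
Near the support of $z$, the radial function $\Psi=|x|-2\sqrt t$ is smooth, and
\[
0<\Psi\le|x|,\qquad \partial_t\Psi+\Delta\Psi=|x|^{-1}-t^{-1/2}\le0 .
\]
Test the inequality for $z$ with $\Psi\chi(x/\rho)$, where $\chi$ is a radial cutoff. The drift term vanishes, and the cutoff errors are $O(1/\rho)$ because $\|z_t\|_1\le1$. Letting $\rho\to\infty$ and using (\ref{moment}), we find for $s<t$
\[
\int z_t\Psi_t\,dx\le\int z_s\Psi_s\,dx\le C\sqrt s .
\]
Letting $s\to0$ gives $z=0$. The same argument applies to $-W$, so $|W|\le Ah$. In particular
\[
Y(t)=\int W_t^2/g_t\,dx
\]
is bounded on $(0,1]$.

\emph{Step 3: decay of $Y$.} With $f=W/g$, the equation gives
\[
(\partial_t+\Gamma U\cdot\nabla-\Delta)(gf^2)=-2g|\nabla f|^2+\frac\Gamma t\,W\,x\cdot V .
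\]
The last term has integral zero, because
\[
\int W\,x\cdot V\,dx=\frac12\iint(x-y)\cdot K_0(x-y)\,W(x)W(y)\,dx\,dy=0 .
\]
Integrate against $\chi(x/\rho)$ and let $\rho\to\infty$, using Step 2. We find that $Y$ is locally absolutely continuous and $Y'=-2\int g|\nabla f|^2$. By (\ref{moment}), $\int gf=0$. The Gaussian Poincar\'e inequality then gives $Y\le2t\int g|\nabla f|^2$. Hence $tY(t)$ is nonincreasing. It tends to $0$ as $t\to0$, so $Y=0$.
\end{proof}

\subsection{Removing the noise}

Let $\varphi_t$ be the flow of $dX=\sum\sigma_k(X)\circ d\beta^k$, and write $A_k=\sigma_k\cdot\nabla$. By \cite{Kunita}, $\varphi_t$ is a smooth area preserving diffeomorphism. Both $\varphi_t$ and $\varphi_t^{-1}$ are locally H\"older continuous in time, with values in every $C^n$. For smooth $\phi$, the function $\psi_t=\phi\circ\varphi_t^{-1}$ solves
\[
d\psi=-\sum_kA_k\psi\,d\beta^k+\frac12\sum_kA_k^2\psi\,dt .
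\]
By (\ref{sym}), a solution $\xi$ of (\ref{NS}) is a continuous semimartingale in $H^{-4}$. Apply It\^o's product rule to $\langle\xi,\psi\rangle$. Since $A_k$ is skew-symmetric, all the terms which contain it cancel, and
\[
d\langle\xi,\psi\rangle=\langle\xi,u\cdot\nabla\psi+\gamma\Delta\psi\rangle\,dt .
\]
Let $\theta_t$ be the image of $\xi_t$ under $\varphi_t^{-1}$, so that $\theta_t=\xi_t\circ\varphi_t$ when $\xi_t$ is a function. We use a countable dense set of functions $\phi$ and change variables. Almost surely, $\theta\in\cX_M$ and
\begin{equation}\label{theta}
\partial_t\theta+\dv(\theta\,B_t\theta)=\gamma\dv(a_t\nabla\theta),\qquad\theta_0=\mu,
\end{equation}
in the sense of distributions. Here $a_t=(D\varphi_t)^{-1}(D\varphi_t)^{-T}$ and
\[
B_tf(x)=\int_\T K_t(x,y)f(y)\,dy,\qquad K_t(x,y)=D\varphi_t(x)^{-1}K\big(\varphi_t(x)-\varphi_t(y)\big).
\]

The rest of the proof is deterministic. We fix a realization of the flow and a time $T$. Constants may depend on these and on $M$. Replacing $\theta_t$ by $\gamma^{-1}\theta_{t/\gamma}$ and $\varphi_t$ by $\varphi_{t/\gamma}$, we may assume $\gamma=1$.

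The field $B_tf$ is divergence free, and $|K_t(x,y)|\le C/|x-y|$. Hence
\begin{equation}\label{BS}
\|B_tf\|_4\le C\|f\|_{4/3},\qquad\|B_tf\|_\infty\le C\|f\|_1^{1/2}\|f\|_\infty^{1/2}.
\end{equation}
Let $S(t,s)$ be the propagator of $\partial_t-\dv(a_t\nabla)$. We use the estimates of Theorem \ref{A:par} for it.

\begin{lemma}\label{linf}
If $\theta\in\cX_M$ solves (\ref{theta}), then $\|\theta_t\|_\infty\le C/t$ for $0<t\le T$.
\end{lemma}

\begin{proof}
Choose $s>0$ with $\theta_s\in L^2$, and set $b_t=B_t\theta_t$. By (\ref{BS}), $\|b_t\|_4^4\le CM^2\|\theta_t\|_2^2$, so $b\in L^4(s,T;L^4)$. We claim that the linear equation
\[
\partial_tf+\dv(bf)=\dv(a\nabla f)
\]
has at most one solution in $L^2(s,T;L^2)$ with a given value at time $s$. Indeed, if $f_s=0$, Duhamel's formula gives
\[
\|f_t\|_2\le C\int_s^t(t-r)^{-3/4}\|b_r\|_4\|f_r\|_2\,dr .
\]
By the Hardy--Littlewood--Sobolev inequality in time, $\|f\|_{L^2L^2}\le C\|b\|_{L^4L^4}\|f\|_{L^2L^2}$ on each interval starting at $s$. The claim follows by dividing $[s,T]$ into intervals on which the norm of $b$ is small.

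Now approximate $b$ in $L^4(s,T;L^4)$ by smooth divergence free fields, and solve the linear equation with value $\theta_s$ at time $s$. The solutions are bounded in $L^\infty(s,T;L^2)$. By the claim, they converge weakly to $\theta$. They satisfy Nash's bound (\ref{nash}), so $\|\theta_t\|_\infty\le CM/(t-s)$ for almost every $t$, and for every $t>s$ by weak continuity. Let $s\to0$.
\end{proof}

\subsection{Blow-up at the initial time}

\begin{proof}[Proof of Theorem \ref{viscous}]
It is enough to show that two solutions $\theta,\theta'\in\cX_M$ of (\ref{theta}) agree on $[0,T]$. Their difference $w=\theta-\theta'$ solves
\[
\partial_tw+\dv F=\dv(a\nabla w),\qquad F=w\,B\theta+\theta'\,Bw,\qquad w_0=0 .
\]
Set
\[
q(t)=\|w_t\|_1+t\|w_t\|_\infty,\qquad\bar q(t)=\sup_{0<s\le t}q(s).
\]
These are bounded, by Lemma \ref{linf}.

\emph{Step 1: an integral inequality.} By Lemma \ref{linf} and (\ref{BS}),
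\[
\|F_s\|_1\le Cs^{-1/4}\|w_s\|_{4/3},\qquad\|F_s\|_\infty\le Cs^{-1/2}\|w_s\|_\infty+Cs^{-1}\|w_s\|_1^{1/2}\|w_s\|_\infty^{1/2}.
\]
Hence
\begin{equation}\label{flux}
\|F_s\|_1+s\|F_s\|_\infty\le Cs^{-1/2}q(s)^{3/4}\big(s\|w_s\|_\infty\big)^{1/4}\le Cs^{-1/2}q(s).
\end{equation}
Since $w_s\to0$ in the weak-$*$ sense as $s\to0$, we have $w_t=-\int_0^tS(t,s)\dv F_s\,ds$. To estimate the $L^\infty$ norm we use $\|F_s\|_1$ for $s<t/2$ and $\|F_s\|_\infty$ for $s>t/2$. This gives
\begin{equation}\label{volterra}
q(t)\le C\int_0^t(t-s)^{-1/2}s^{-1/2}\,q(s)^{3/4}\big(s\|w_s\|_\infty\big)^{1/4}ds .
\end{equation}
If $\bar q(t_0)=0$ for some $t_0>0$, then (\ref{volterra}) and the singular Gronwall lemma give $q=0$ on $(0,T]$, and we are done.

Assume therefore that $\bar q(t)>0$ for all $t>0$. We can choose $t_i\to0$ with $q(t_i)\ge\frac12\bar q(t_i)$. By (\ref{volterra}),
\[
\frac12\le C\int_0^1(1-s)^{-1/2}s^{-1/2}\Big(\frac{st_i\|w_{st_i}\|_\infty}{\bar q(t_i)}\Big)^{1/4}ds .
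\]
The ratio in the integral is at most $1$. By dominated convergence, it cannot tend to $0$ for every $s$. Passing to a subsequence, we find $s_0\in(0,1)$ and $c>0$ such that
\begin{equation}\label{nonzero}
t_i\|w_{s_0t_i}\|_\infty\ge c\,\bar q(t_i)\qquad\text{for all }i .
\end{equation}

\emph{Step 2: compactness.} Let $[\,\cdot\,]$ denote the $C^{1/2}$ seminorm in space. Apply Duhamel's formula on $[t/2,t]$, together with (\ref{holder}), (\ref{flux}) and Lemma \ref{linf}. We get
\begin{equation}\label{hold}
[w_t]\le Ct^{-5/4}\bar q(t),\qquad[\theta_t]+[\theta_t']\le Ct^{-5/4}.
\end{equation}
Let $x_i$ be a maximum point of $|w_{s_0t_i}|$. We may assume that $x_i\to x_*$. With $r_i=\sqrt{t_i}$ define, for $0<t\le1$,
\[
\Theta_i(t,x)=t_i\,\theta(t_it,x_i+r_ix),\qquad W_i(t,x)=\frac{t_i}{\bar q(t_i)}\,w(t_it,x_i+r_ix),
\]
and define $\Theta_i'$ from $\theta'$ in the same way. These functions live on the torus of side $2\pi/r_i$. The quantity $\|\cdot\|_1+t\|\cdot\|_\infty$ is at most $C$ for $\Theta_i$ and $\Theta_i'$, and at most $1$ for $W_i$.

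The rescaled functions solve the equations for $\theta$, $\theta'$ and $w$, with $a$ and $K_t$ replaced by
\[
a^i(t,x)=a_{t_it}(x_i+r_ix),\qquad K^i_t(x,y)=r_iK_{t_it}(x_i+r_ix,x_i+r_iy).
\]
Since $\varphi_t$ tends to the identity in $C^2$ as $t\to0$, we have $a^i\to I$ and $\nabla a^i\to0$ uniformly. For the same reason, $K_t^i(x,y)\to K_0(x-y)$ locally uniformly off the diagonal. Also $|K_t^i(x,y)|\le C/|x-y|$, with the distance of the rescaled torus.

The rescaled fluxes have $L^1$ norm at most $Ct^{-1/2}$. So, if $f_i$ is any of the three functions and $\phi\in C_c^\infty(\R^2)$, then for large $i$
\begin{equation}\label{time}
\Big|\frac d{dt}\langle f_i(t),\phi\rangle\Big|\le C_\phi\,t^{-1/2}.
\end{equation}
By (\ref{hold}), $[f_i(t)]\le Ct^{-5/4}$. These two bounds imply local equicontinuity. Along a subsequence, $\Theta_i,\Theta_i',W_i$ converge locally uniformly on $(0,1]\times\R^2$ to functions $\Theta,\Theta',W$, which obey the same $L^1$ and $L^\infty$ bounds. By (\ref{nonzero}),
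\begin{equation}\label{nz}
|W(s_0,0)|\ge c .
\end{equation}

The velocities also converge locally uniformly, to $K_0*\Theta$, $K_0*\Theta'$ and $K_0*W$. Indeed, in $\int K^i_t(x,y)f_i(t,y)\,dy$ the regions $|x-y|<\delta$ and $|x-y|>1/\delta$ contribute $O(\delta/t)$, uniformly in $i$, and the integrand converges uniformly in between. Thus $\Theta$ and $\Theta'$ solve the planar vorticity equation
\begin{equation}\label{plane}
\partial_t\Theta+\dv(\Theta\,K_0*\Theta)=\Delta\Theta ,
\end{equation}
and
\begin{equation}\label{lin}
\partial_tW+\dv(W\,K_0*\Theta+\Theta'\,K_0*W)=\Delta W .
\end{equation}

\emph{Step 3: the initial traces.} Integrating (\ref{time}) from $0$ gives
\[
|\langle W_i(t),\phi\rangle|\le C_\phi\sqrt t,\qquad\Big|\langle\Theta_i(t),\phi\rangle-\int\phi\Big(\frac{y-x_i}{r_i}\Big)\mu(dy)\Big|\le C_\phi\sqrt t ,
\]
and the second bound also holds for $\Theta_i'$. Hence $W_t\to0$ in the sense of distributions as $t\to0$.

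The $|\mu|$-measure of the punctured ball $\{0<|y-x_*|<\rho\}$ tends to $0$ with $\rho$. So only the atom of $\mu$ at $x_*$ contributes to the limit of the last integral. Along a further subsequence, $(x_*-x_i)/r_i$ either converges to a point $\zeta$ or tends to infinity. In the first case put $\Gamma=\mu(\{x_*\})$. In the second case put $\Gamma=0$ and $\zeta=0$. In both cases, $\Theta_t$ and $\Theta'_t$ converge to $\Gamma\delta_\zeta$ as $t\to0$. They are bounded in $L^1$, so the convergence holds against every function in $C_0(\R^2)$.

\emph{Step 4: conclusion.} The fluxes in (\ref{plane}) are bounded in $L^1\cap L^\infty$, locally in $t>0$. Hence $\Theta$ and $\Theta'$ satisfy Duhamel's formula between positive times, and they belong to $C((0,1);L^1\cap L^\infty)$. By Theorem \ref{A:GW},
\[
\Theta_t=\Theta_t'=\Gamma g_t(\cdot-\zeta).
\]
After a translation, (\ref{lin}) is the equation of Lemma \ref{liouville}. So $W=0$, which contradicts (\ref{nz}).
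\end{proof}

\appendix
\section{Known results used in the proofs}

The first result is It\^o's formula for the square of the norm; see \cite{Krylov}.

\begin{theorem}\label{A:ito}
Let $V\subset H\subset V^*$ be a Gelfand triple of separable Hilbert spaces. Let $df=v\,dt+\sum_kh_k\,d\beta^k$ in $V^*$ on $[s,T]$, with progressively measurable coefficients. Assume that, almost surely, $f_s\in H$ and
\[
\int_s^T\Big(\|f\|_V^2+\|v\|_{V^*}^2+\sum_k\|h_k\|_H^2\Big)dt<\infty .
\]
Then $f$ is continuous in $H$, and
\[
d\|f\|_H^2=\Big(2\langle v,f\rangle+\sum_k\|h_k\|_H^2\Big)dt+2\sum_k(f,h_k)_H\,d\beta^k .
\]
\end{theorem}

\begin{theorem}\label{A:visc}
Let $\eta>0$ and $\mu\in L^2$. Then (\ref{E}) has a solution which is adapted to the completed Brownian filtration and has paths in $C([0,T];L^2)\cap L^2(0,T;H^1)$ for every $T$. The norms $\|\xi_t\|_1$ and $\|\xi_t\|_2$ are almost surely nonincreasing.
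\end{theorem}

Existence is a case of the variational theory in $H^1\subset L^2\subset H^{-1}$; see for instance \cite{AgV}. By (\ref{corr}) the equation is coercive, with constant $2\eta$. The nonlinear term is orthogonal to $\xi$, and
\[
\|\dv(f\,K*f')\|_{H^{-1}}\le C\|f\|_{H^{1/2}}\|f'\|_{H^{1/2}} .
\]
For a smooth convex function $\Phi$ with bounded second derivative, It\^o's formula \cite{Krylov} and (\ref{corr}) give
\[
d\int\Phi(\xi)\,dx=-\eta\int\Phi''(\xi)|\nabla\xi|^2\,dx\,dt\le0 .
\]
The monotonicity follows by taking $\Phi(r)=r^2$, and $\Phi(r)=(r^2+\delta)^{1/2}$ with $\delta\to0$.

\begin{theorem}\label{A:par}
Let $a_t(x)$, $0\le t\le T$, be symmetric and uniformly elliptic on $\T$, and H\"older continuous in $t$ with values in $C^3$. For $1\le p\le q\le\infty$ and $\vartheta=1/p-1/q$, the propagator of $\partial_t-\dv(a_t\nabla)$ satisfies
\begin{gather*}
\|S(t,s)\|_{L^p\to L^q}\le C(t-s)^{-\vartheta},\\
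\|\nabla S(t,s)\|_{L^p\to L^q}+\|S(t,s)\dv\|_{L^p\to L^q}\le C(t-s)^{-\frac12-\vartheta}.
\end{gather*}
If $b$ is smooth and divergence free, the solutions of $\partial_tf+b\cdot\nabla f=\dv(a\nabla f)$ satisfy
\begin{equation}\label{nash}
\|f_t\|_\infty\le C(t-s)^{-1}\|f_s\|_1,\qquad0\le s<t\le T,
\end{equation}
with $C$ independent of $b$.
\end{theorem}

The first part follows from the Gaussian bounds on the fundamental solution and its gradient \cite[Chapters 1 and 9]{Friedman}, applied to the equation and to its adjoint, which has the same form. Estimate (\ref{nash}) is Nash's bound \cite{Nash}. Its proof uses only the $L^1$ contraction and the $L^2$ energy identity, and the drift affects neither. Writing $S(t,s)=S(t,\frac{t+s}2)S(\frac{t+s}2,s)$ and interpolating, one also obtains, for the $C^{1/2}$ seminorm,
\begin{equation}\label{holder}
[S(t,s)f]\le C(t-s)^{-1/4}\|f\|_\infty,\qquad[S(t,s)\dv F]\le C(t-s)^{-3/4}\|F\|_\infty .
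\end{equation}

The last result is due to Gallay and Wayne \cite{GW}. It is also a special case of \cite[Theorem 1.1]{GG}.

\begin{theorem}\label{A:GW}
Let $\Theta\in C((0,1);L^1\cap L^\infty(\R^2))$ be a mild solution of (\ref{plane}) with $\sup_t\|\Theta_t\|_1<\infty$. If $\Theta_t\to\Gamma\delta_0$ in the weak-$*$ sense as $t\to0$, for some $\Gamma\in\R$, then $\Theta_t=\Gamma g_t$.
\end{theorem}

\end{document}
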